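\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathscr H}
\newcommand{\YY}{\mathscr Y}
\newcommand{\hh}{\mathfrak h}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\wK}{\widetilde K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The Semisuper Efimov Law for Four Bosons in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider four bosons in the plane with a short-range three-body force at its binding threshold. We prove Nishida's law for the bound state energies in the sharp form $E_n=-C\exp(-\frac2{27}(\pi n+\theta)^2)(1+O(1/n))$, and we compute $C$ from three-body data. We also prove the Efimov effect predicted by Nishida and Son for five bosons on the line.
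\end{abstract}

\section{Introduction}

A short-range force that is just too weak to bind a cluster may bind infinitely many states when one more particle is added. Three laws for the energies $E_n$ of such states are known in physics. For three particles in space, $\log|E_n|$ is asymptotically linear in $n$ \cite{Efimov}. For three fermions in the plane it is exponential in $n$ \cite{NMS}. For four bosons in the plane with a resonant three-body force, Nishida \cite{Nishida} predicted that $\log|E_n|\sim-2\pi^2n^2/27$, and he called this the semisuper Efimov effect. The first two laws have been proved to leading order \cite{Sobolev,Gridnev}. Here we prove the third, and we determine $E_n$ up to a factor that tends to one.

The Hilbert space is $\HH=L^2_{\rm sym}(X)$, where $X=\{x\in(\R^2)^4:\sum_i x_i=0\}$. On $X$ we use the orthonormal coordinates
\[
r=\frac{x_2-x_1}{\sqrt2},\qquad \rho=\sqrt{\frac23}\Big(x_3-\frac{x_1+x_2}2\Big),\qquad R=\frac{\sqrt3}2\Big(x_4-\frac{x_1+x_2+x_3}3\Big),
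\]
and we set $\xi=(r,\rho)\in\R^4$. The Hamiltonian is
\begin{equation}\label{H}
H=H_0-\sum_{i<j<k}V_{ijk},\qquad H_0=-\Delta,\qquad V_{123}=V(\xi).
\end{equation}
The potential $V$ is real, bounded, compactly supported and invariant under permutations of the three particles. We assume that the three-body operator $h=-\Delta-V$ in $L^2(\R^4)$ is resonant:
\begin{equation}\tag{R}
h\ge0,\quad\text{and $h\psi_0=0$ has a solution $\psi_0\neq0$ that vanishes at infinity.}
\end{equation}
For example, every nonzero $V\ge0$ has a multiple that satisfies (R). By Lemma~\ref{lm:D}, the solution is unique up to a factor and may be normalized by $\int V\psi_0=4\pi$. With Euler's constant $\gamma$ we define
\begin{equation}\label{kappa}
\kappa=1-2\gamma-\frac1{16\pi^2}\iint (V\psi_0)(\xi)\,\log\frac{|\xi-\xi'|^2}4\,(V\psi_0)(\xi')\dd\xi\dd\xi'.
\end{equation}

Our starting point is the method of Griesemer, Hofacker and Linden \cite{GHL}, who use Bose symmetry to express all interaction terms through one of them. Let $v=|V|^{1/2}$, and let $J$ be multiplication by $1$ where $V\geq 0$ and by $-1$ elsewhere. Put $\hh=L^2_{\rm sym}(\R^4)$ and $\widetilde\HH=L^2(\R^2,\mathrm dq;\hh)$. Define $A:\HH\to\widetilde\HH$ by $A\Psi=2v\widehat\Psi$, where the hat is the Fourier transform from $R$ to $q$. Then $H=H_0-A^*JA$, and for $z>0$ with $-z\notin\sigma(H)$ the Krein formula reads
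\begin{gather}
(H+z)^{-1}=(H_0+z)^{-1}+(H_0+z)^{-1}A^*\,\Gamma(z)^{-1}A(H_0+z)^{-1},\notag\\
\Gamma(z)=J-A(H_0+z)^{-1}A^*.\label{Gamma}
\end{gather}
The kernel of $\Gamma(z)$ can be written down in terms of Green's functions. Its analysis as $z\to0$ gives the main result.

\begin{theorem}\label{thm1}
Assume {\rm(R)}. Then the negative spectrum of $H$ consists of infinitely many eigenvalues $E_1\le E_2\le\dots$, counted with multiplicity, and all but finitely many of them are simple. There is $\theta\in\R$ such that, as $n\to\infty$,
\begin{equation}\label{law}
E_n=-C_*\,e^{\kappa}\exp\Big(-\frac2{27}(\pi n+\theta)^2\Big)\big(1+O(n^{-1})\big),
\end{equation}
where
\[
C_*=\exp\Big(\frac{9\pi^2}{16}-\frac{27}8\,\mathrm{Li}_2\Big(\frac19\Big)-\frac1{54}\Big)\approx171.9,\qquad \mathrm{Li}_2(x)=\sum_{k\ge1}\frac{x^k}{k^2}.
\]
\end{theorem}

\noindent\emph{Remarks}
\begin{enumerate}
\item Let $N(z)$ be the dimension of the spectral subspace of $H$ for $(-\infty,-z)$. The theorem implies
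\[
N(z)=\frac1\pi\sqrt{\frac{27}2\log\frac1z}+O(1)\quad(z\to0),\qquad \frac{E_{n-1}E_{n+1}}{E_n^2}\to e^{-4\pi^2/27}.
\]
\item The number $\theta$ is the phase of a four-body solution at zero energy, and we do not compute it. It is the only four-body quantity in \eqref{law}.
\item The potential may change sign and need not be rotation invariant. Zero is allowed to be an eigenvalue of $H$.
\end{enumerate}

Part of the argument applies to five bosons on the line. There the potential is a four-body potential, $\xi\in\R^3$, and the sum in \eqref{H} runs over the five quadruples. The following was predicted in \cite{NS}.

\begin{theorem}\label{thm2}
For five bosons on the line with a bounded, compactly supported, symmetric four-body potential satisfying {\rm(R)} in $L^2(\R^3)$,
\[
\lim_{z\to0}\frac{N(z)}{\log(1/z)}=\frac{s_0}{2\pi},
\]
where $s_0\approx1.247$ is the positive root of $\sqrt{15}\,s\sinh(\pi s/2)=16\cosh(s\arcsin\frac14)$.
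\end{theorem}

The proof of Theorem~\ref{thm1} has three parts. First we bound $N(z)$ from above with an error $O(1)$. Then we construct a solution of $\Gamma(0)\chi=0$ that oscillates as $q\to0$. Finally we use this solution to place an eigenvalue at each position in \eqref{law}. The upper bound leaves room for only finitely many other eigenvalues.

The Efimov effect for three particles was first proved by Yafaev \cite{Yafaev}, see also \cite{OS,Tamura}. The idea of separating the resonance from a compact remainder in a Birman--Schwinger operator is taken from \cite{Yafaev,Sobolev}, and it also underlies \cite{Gridnev}. The coefficient $2/27$ comes from the formal calculation in \cite{Nishida}. The index argument in Section~\ref{sec:zero} is of a kind familiar from elliptic theory on cylindrical ends \cite{LM}. For pair forces, Barth, Bitter and Vugalter \cite{BBV} exclude an Efimov effect for four or more particles on the line and for five or more in the plane. The closest result to ours is that of Rau and Schulz \cite{RS}, which we quote from memory: four particles in the plane with resonant three-body forces can have infinitely many bound states. We know of no earlier proof of the asymptotics of $N(z)$ in either theorem, even to leading order.

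Sections~\ref{sec:aux} and~\ref{sec:kernel} compute and estimate $\Gamma(z)$. Sections~\ref{sec:count}--\ref{sec:quasi} contain the three parts described above, and Section~\ref{sec:proof} completes the proofs. Appendix~\ref{appA} concerns Green's functions, and Appendix~\ref{appB} contains the identities that relate $H$ to $\Gamma(z)$.

\medskip\noindent\emph{Notations.} We set $\beta=27/8$, $\ell(\lambda)=\log(1+1/\lambda)$ and $P_\pm=(1\pm J)/2$. For a function $F$ on $\R^2$, $F^\circ$ is its angular mean. If $F$ is operator-valued, $\|F\|_2$ is the $L^2$-norm of $q\mapsto\|F(q)\|$. The positive constants $C,c$ may depend on $V$, but not on $z$.

\section{Auxiliary operators}\label{sec:aux}

If $F$ is symmetric in the first three particles, then four times its full symmetrization is $F+(14)F+(24)F+(34)F$. The three transpositions contribute equally to the quadratic form of \eqref{Gamma}. Hence
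\begin{equation}\label{split}
(\Gamma(z)\chi)(q)=D(q^2+z)\chi(q)-(K_z\chi)(q),\qquad D(\lambda)=J-v(-\Delta+\lambda)^{-1}v.
\end{equation}
Here $D(\lambda)$ acts in $\hh$ and increases with $\lambda$, and $K_z$ is the compression of $3v(H_0+z)^{-1}(34)v$ to $\widetilde\HH$.

Let $(k,p,q)$ be the momenta conjugate to $(r,\rho,R)$. The transposition $(34)$ fixes $k$ and maps $(p,q)$ to $(p',q')=\frac13(p+\sqrt8q,\sqrt8p-q)$. In the variables $(q,q')$ we have $\mathrm dp=\frac98\mathrm dq'$ and
\[
p=\frac{q+3q'}{\sqrt8},\qquad p'=\frac{q'+3q}{\sqrt8},\qquad Q:=p^2+q^2=p'^2+q'^2=\frac98\Big(q^2+q'^2+\frac23q\cdot q'\Big).
\]
In particular $Q$ is comparable to $q^2+q'^2$. The integration over $k$ produces the Green's function $G^2_\lambda$ of $-\Delta+\lambda$ in $\R^2$. Let $\GG(\lambda)$ be the operator in $L^2(\R^4)$ with kernel $v(r,\rho)G^2_\lambda(r-r')v(r',\rho')$. Then $K_z$ has the operator-valued kernel
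\begin{equation}\label{K}
K_z(q,q')=\frac{\beta}{4\pi^2}\,e^{ip\cdot\rho}\,\GG(Q+z)\,e^{-ip'\cdot\rho},
\end{equation}
compressed to $\hh$. We use \eqref{K} for $z=0$ as well. Note that $K_z(q,q')^*=K_z(q',q)$. We also define
\[
\wK_z(q,q')=K_z(q,q')-K_z(q,0),\qquad \ph=Jv\psi_0,\qquad v_0=\frac v{4\pi},
\]
so that $\ip{v_0}\ph=1$.

\section{The operator $\Gamma(z)$ near $z=0$}\label{sec:kernel}

\subsection{The operator $D(\lambda)$}

In this subsection $t=\log(1/\lambda)$. By \eqref{G4}, for small $\lambda$,
\begin{equation}\label{Dexp}
D(\lambda)=D(0)+\lambda t\pr{v_0}+\lambda D_1+D_2(\lambda),\qquad \|D_2\|+\lambda\|D_2'\|\le C\lambda^2t,
\end{equation}
where $D_1$ is bounded and $\ip\ph{D_1\ph}=\kappa$. We set
\[
d(\lambda)=\lambda(t+\kappa),\qquad \Theta(\lambda)=D(\lambda)\ph/d(\lambda).
\]

\begin{lemma}\label{lm:D}
Up to a factor, $\psi_0$ is unique and positive, and then $\int V\psi_0>0$. The kernel of $D(0)$ is $\C\ph$. For $\lambda>0$ the operator $D(\lambda)$ is invertible, with inverse bounded uniformly for $\lambda$ away from zero. As $\lambda\to0$,
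\begin{equation}\label{Dinv}
D(\lambda)^{-1}=\frac{\pr\ph}{d(\lambda)}+O(1),\qquad \|\Theta'(\lambda)\|\le\frac C{\lambda t^2}.
\end{equation}
\end{lemma}

\begin{proof}
A real solution $\psi$ as in (R) equals $G_0^4*V\psi$. It has finite Dirichlet integral and minimizes the nonnegative form of $h$. So does $|\psi|$, which therefore solves the equation and has no zeros by Harnack's inequality. This gives positivity and uniqueness. Since $\psi_0$ is positive and harmonic near infinity, $\psi_0\ge c|\xi|^{-2}$ there, and so $\int V\psi_0>0$.

The operator $D(\lambda)-J$ is compact for $\lambda\ge0$ and tends to zero as $\lambda\to\infty$. The map $\chi\mapsto G^4_\lambda*v\chi$ identifies $\ker D(\lambda)$ with the solutions of $(h+\lambda)\psi=0$ that vanish at infinity. This proves the claims on the kernel and on invertibility.

In the decomposition $\hh=\C\ph\oplus\ph^\perp$, the second diagonal block of $D(\lambda)$ has a bounded inverse for small $\lambda$, and the off-diagonal blocks are $O(\lambda t)$. The Schur complement is therefore $\|\ph\|^{-2}(d+O(d^2))$, which gives the first part of \eqref{Dinv}. For the second part, differentiate $\Theta=(tv_0+D_1\ph)/(t+\kappa)+D_2\ph/d$.
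\end{proof}

If $V$ changes sign, then $D(\lambda)$ is indefinite. The next lemma provides subspaces on which it is nonnegative.

\begin{lemma}\label{lm:graph}
For $\lambda\ge0$ let $\mathfrak g_\lambda=\{\chi\in\hh:P_-D(\lambda)\chi=0\}$. Then $P_+:\mathfrak g_\lambda\to P_+\hh$ is an isomorphism, and
\begin{equation}\label{coer}
\ip\chi{D(\lambda)\chi}\ge c_\lambda\operatorname{dist}(\chi,\ker D(\lambda))^2\qquad(\chi\in\mathfrak g_\lambda)
\end{equation}
with $c_\lambda>0$. If $\chi=f\ph+\chi'\in\mathfrak g_0$ with $f\in\C$ and $\chi'\perp\ph$, then for small $\lambda$,
\begin{equation}\label{Dlow}
\ip\chi{D(\lambda)\chi}\ge\lambda(t-C)|f|^2+c\|\chi'\|^2.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $P_-D(\lambda)P_-\le-P_-$. We apply \eqref{B2} to $h\ge0$ and obtain $\ip\chi{D\chi}\ge\ip{D\chi}{JD\chi}$ for $\lambda>0$, hence also for $\lambda=0$. On $\mathfrak g_\lambda$ the right side equals $\|D\chi\|^2$. This implies \eqref{coer}, because $D(\lambda)$ is a Fredholm operator. For \eqref{Dlow}, combine \eqref{coer} at $\lambda=0$ with \eqref{Dexp} and the inequality $t|f+a|^2\ge(t-1)|f|^2-t^2|a|^2$, where $a=\ip{v_0}{\chi'}$.
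\end{proof}

\subsection{The operator $K_z$}

\begin{lemma}\label{lm:K}
Let $0\le z\le1$. Then
\begin{gather}
\|K_z(q,q')\|\le C\ell(Q),\qquad \|\partial_zK_z(q,q')\|\le C(Q+z)^{-1},\label{K1}\\
\|\wK_z(q,q')\|\le C(1+|q|)^{-1}\log(1+|q'|/|q|).\label{K2}
\end{gather}
For $|q|,|q'|\le1$,
\begin{equation}\label{K3}
\ip\ph{K_z(q,q')\ph}=\frac\beta\pi\log\frac1{Q+z}+m_z(q,q'),
\end{equation}
where $m_z$ is H\"older continuous with exponent $3/4$, uniformly in $z$. In particular,
\begin{equation}\label{K4}
|m_z(q,q')-m_z(q,0)-m_z(0,q')+m_z(0,0)|\le C\min(|q|,|q'|)^{3/4}.
\end{equation}
For $|q'|\le1/2$, with the angular mean taken in $q'$,
\begin{equation}\label{K5}
\|\wK_z(\cdot,q')\|_2\le C|q'|\,\big|\log|q'|\big|^{1/2},\qquad \|\wK_z^\circ(\cdot,q')\|_2\le C|q'|.
\end{equation}
The operator $K_z$ is compact, and $\|\partial_zK_z\|\le C$.
\end{lemma}

\begin{proof}
The bounds \eqref{K1} follow from Lemma~\ref{lm:G}. By the same lemma, $K_z(q,q')=\frac\beta\pi\ell(Q+z)\pr{v_0}+M_z$, where $M_z$ is the compression of
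\[
\frac\beta\pi\ell(Q+z)\Big(|e^{ip\cdot\rho}v_0\rangle\langle e^{ip'\cdot\rho}v_0|-\pr{v_0}\Big)+\frac\beta{4\pi^2}e^{ip\cdot\rho}\GG_1(Q+z)e^{-ip'\cdot\rho}.
\]
The bracket has norm at most $C\min(1,\sqrt Q)$, the variable $\rho$ is bounded on the support of $v$, and $|\nabla Q|\le C\sqrt Q$. For the gradient in $(q,q')$ this gives
\[
\|\nabla M_z\|\le C\ell(Q),\qquad \|\nabla K_z\|\le CQ^{-1/2}(1+\sqrt Q)^{-1}.
\]
Integration along segments yields \eqref{K2} and \eqref{K3}.

The first bound in \eqref{K5} follows from \eqref{K2}, and so does the part $|q|\le2|q'|$ of the second. For $|q|>2|q'|$, the term $M_z$ contributes at most $C|q'|\ell(q^2)$. The angular mean of $\ell(Q(q,q')+z)-\ell(Q(q,0)+z)$ is $O(q'^2/q^2)$ by Taylor's formula, because the linear term averages to zero. Both bounds have $L^2$-norm $O(|q'|)$ on this region.

By \eqref{K1} and \eqref{Schur}, $K_z$ and $\partial_zK_z$ are uniformly bounded operators. It remains to prove compactness for $z>0$. The resolvent of $H_0$ is a norm limit of convolutions with functions in $C_c(X)$. If it is replaced by such a convolution, then $K_z$ becomes the compression of an operator with a bounded, compactly supported kernel, since $V_{123}$ and $V_{124}$ together confine all coordinates.
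\end{proof}

\section{An upper bound on $N(z)$}\label{sec:count}

\begin{proposition}\label{pr:count}
For small $z>0$ we have $N(z)\le\frac2\pi\sqrt{\beta\log(1/z)}+C$.
\end{proposition}

\begin{proof}
Let $\BB=\{|q|<q_0\}$ with a small $q_0$ to be fixed below, and let $z\le q_0^2$. Given $\Psi$ in the form domain of $H$, Lemma~\ref{lm:graph} provides a unique $\chi\in\widetilde\HH$ with $P_+\chi=P_+A\Psi$ such that $\chi(q)\in\mathfrak g_0$ for $q\in\BB$ and $\chi(q)\in\mathfrak g_{q_0^2}$ otherwise. It depends linearly on $\Psi$. We shall impose linear conditions on $\chi$ that imply $\ip\chi{\Gamma(z)\chi}\ge0$. By \eqref{B3}, their number is an upper bound for $N(z)$.

\medskip\noindent\emph{Step 1. The diagonal part.} Write $\chi=f\ph+\chi'$, where $f$ is supported in $\BB$ and $\chi'(q)\perp\ph$ on $\BB$. Put $\lambda=q^2+\frac89z$ and $t=\log(1/\lambda)$. By Lemma~\ref{lm:graph} and the monotonicity of $D$,
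\[
\int\ip{\chi(q)}{D(q^2+z)\chi(q)}\dd q\ge\int\lambda(t-C)|f|^2\dd q+c_0\|\chi'\|^2.
\]
Here $c_0$ depends on $q_0$, but $C$ does not. Our first condition is $\int f=0$.

\medskip\noindent\emph{Step 2. Removal of $\chi'$.} Since $K_0$ is compact and $K_z\to K_0$, finitely many conditions ensure that $\ip{\chi'}{K_z\chi'}\le\frac12c_0\|\chi'\|^2$ for small $z$. Since $\int f=0$, we have $K_z(f\ph)=\int\wK_z(\cdot,q')\ph f(q')\dd q'$. By \eqref{K5}, this is a Hilbert--Schmidt operator applied to $|q|f$, and its Hilbert--Schmidt norm is bounded uniformly in $z$. A bounded number of conditions on $f$ therefore gives $\|K_z(f\ph)\|^2\le\frac12c_0\int q^2|f|^2$. Then
\[
2|\ip{\chi'}{K_z(f\ph)}|\le\tfrac12c_0\|\chi'\|^2+\int q^2|f|^2\dd q.
\]

\medskip\noindent\emph{Step 3. The remaining exchange term.} In \eqref{K3} we may drop terms that depend on only one variable. By \eqref{K4}, the contribution of $m_z$ is at most $C(\int|q|^{3/8}|f|)^2\le C\int q^2|f|^2$. Moreover,
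\[
\Big|\log\frac{9/8}{Q+z}-\min(t,t')\Big|\le C\frac{|q||q'|}{q^2+q'^2},
\]
and by \eqref{Schur} this error contributes at most $C\int q^2|f|^2$. Altogether,
\[
\ip\chi{\Gamma(z)\chi}\ge\int\lambda(t-C_0)|f|^2\dd q-\frac\beta\pi\iint\min(t,t')\overline{f(q)}f(q')\dd q\dd q',
\]
where $C_0$ is independent of $q_0$. We now fix $q_0$ so that $t\ge C_0+1$ on $\BB$.

\medskip\noindent\emph{Step 4. Counting.} On $\BB$ the variable $t$ ranges over an interval with endpoints $t_1$ and $t_2=\log(9/(8z))$. Let $u(t)=\int_t^{t_2}e^{-t'}f^\circ\dd t'$. Then $u(t_1)=u(t_2)=0$, and the last display is bounded below by
\[
\pi\int_{t_1}^{t_2}\big((t-C_0)|u'|^2-\beta|u|^2\big)\dd t.
\]
The Euler equation of this form is solved by the Bessel functions of order zero with argument $2\sqrt{\beta(t-C_0)}$. By Sturm's oscillation theorem, the form has at most $\frac2\pi\sqrt{\beta t_2}+C$ negative eigenvalues. We impose one more condition for each of them.
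\end{proof}

\section{A solution at zero energy}\label{sec:zero}

From now on $\BB=\{|q|<q_0\}$, where $q_0$ is so small that \eqref{Dinv} and $\log(1/\lambda)\ge2|\kappa|+2$ hold for $\lambda\le2q_0^2$. On $\BB$ we use the polar angle $\omega$ and the variable $t=\log(1/q^2)>t_0:=\log(1/q_0^2)$. Thus $\mathrm dq=\frac12e^{-t}\mathrm dt\,\mathrm d\omega$.

The solution of $\Gamma(0)\chi=0$ that we need is not absolutely integrable at $q=0$. We therefore treat the integral of its singular part as a separate unknown $\alpha$. The other unknown is $w(q)=D(q^2)\chi(q)$, which we take in
\[
\YY=L^2\big(\R^2,\max(1,|q|^{-7/4})\dd q;\hh\big).
\]
For $w\in\YY$ we define
\begin{equation}\label{fchi}
f=1_\BB\frac{\ip\ph w}{d(q^2)},\qquad g=q^2f,\qquad \chi'=D(q^2)^{-1}w-f\ph.
\end{equation}
By Lemma~\ref{lm:D}, the map $w\mapsto\chi'$ is bounded from $\YY$ to $\widetilde\HH$. Also $\iint|g|^2e^{-t/8}\dd t\dd\omega<\infty$. For $(w,\alpha)\in\YY\oplus\C$ let
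\begin{equation}\label{T}
\TT(w,\alpha)=w-K_0\chi'-\int\wK_0(\cdot,q')\ph f(q')\dd q'-\alpha K_0(\cdot,0)\ph.
\end{equation}

\begin{lemma}\label{lm:Fred}
The operator $\TT:\YY\oplus\C\to\YY$ is a Fredholm operator of index one.
\end{lemma}

\begin{proof}
We show that the last three terms of \eqref{T} are compact. The last one has rank one. The operator $K_0$ is compact in $\widetilde\HH$, and by \eqref{K1} it is bounded from $\widetilde\HH$ to $L^\infty$. Since the weight of $\YY$ is locally integrable, $K_0:\widetilde\HH\to\YY$ is compact. Finally, \eqref{K2} gives
\begin{equation}\label{KY}
\|\wK_0(\cdot,q')\ph\|_\YY^2\le C|q'|^{1/4}\qquad(q'\in\BB).
\end{equation}
So the integral in \eqref{T} defines an operator whose squared Hilbert--Schmidt norm is at most $C\int_\BB q^2d(q^2)^{-2}\dd q\le C\int_{t_0}^\infty t^{-2}\dd t$.
\end{proof}

To describe the elements of $\ker\TT$, we introduce
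\begin{equation}\label{u}
u(t)=\frac\alpha\pi-\int_{t_0}^tg^\circ(t')\dd t'=\frac1\pi\Big(\alpha-\int_{q^2>e^{-t}}f\dd q\Big)
\end{equation}
and, with the constant $\mu=\frac{\pi^2}6-\mathrm{Li}_2(\frac19)$,
\begin{equation}\label{x}
s=t+\kappa+\beta\mu,\qquad x=2\sqrt{\beta s}.
\end{equation}

\begin{lemma}\label{lm:asym}
Let $(w,\alpha)\in\ker\TT$. There is $\mathbf a=(a_1,a_2)\in\C^2$, depending linearly on $(w,\alpha)$, such that the Bessel functions $Z_\nu=a_1\mathrm J_\nu+a_2\mathrm Y_\nu$ satisfy
\begin{equation}\label{asym}
u(t)=Z_0(x)+O(t^{-5/4}),\qquad g(t,\omega)=\sqrt{\beta/s}\,Z_1(x)+O(t^{-7/4}).
\end{equation}
Moreover, for all $t,t'>t_0$ and all $\omega,\omega'$,
\begin{equation}\label{slow}
|g(t,\omega)-g(t',\omega')|\le Ct^{-5/4}(1+|t-t'|)^3.
\end{equation}
If $\mathbf a=0$, then $u$ and $g$ are $O(e^{-t/8})$.
\end{lemma}

\begin{proof}
\emph{Step 1. A scalar equation.} By \eqref{K1}, \eqref{K2} and the Cauchy--Schwarz inequality, $\TT(w,\alpha)=0$ implies that $g=O(e^{t/16})$ pointwise. We take the inner product of this equation with $\ph$. The term $\ip\ph{(K_0\chi')(q)}$ is a constant plus $O(|q|^{1/2})$, by the adjoint of \eqref{K5}. The same holds for the terms containing $m_0$, because \eqref{K4} is bounded by $C|q|^{1/2}|q'|^{1/4}$ and $\int|q|^{1/4}|f|<\infty$. For the logarithm in \eqref{K3} we use
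\begin{gather*}
\log\frac{Q(q,q')}{Q(q,0)}=(t-t')_++L(t-t',\omega-\omega'),\\
L(\tau,\omega)=\log\big(1+e^{-|\tau|}+\tfrac23e^{-|\tau|/2}\cos\omega\big).
\end{gather*}
Note that $|L|\le Ce^{-|\tau|/2}$. The result is
\begin{equation}\label{scalar}
(t+\kappa)g+\beta\,L*g=U(t)+O(e^{-t/4}),\qquad U'=\beta u,
\end{equation}
where the convolution is taken over $t'>t_0$ with the measure $\mathrm dt'\,\mathrm d\omega'/2\pi$.

The integral of $L$ over $\R\times S^1$ is $\mu$. Indeed,
\[
L=\log(1+e^{-|\tau|})+\log\Big(1+\frac{\cos\omega}{3\cosh(\tau/2)}\Big).
\]
The first term has integral $\pi^2/6$. We expand the second in a power series. The mean of $\cos^{2k}\omega$ times $\int\cosh^{-2k}(\tau/2)\dd\tau$ equals $2/k$, so this term has integral $-\sum_k9^{-k}k^{-2}$.

\medskip\noindent\emph{Step 2. Variation of constants.} Put $\eps=g-U/s$. Then \eqref{scalar} becomes
\begin{equation}\label{ode}
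s\eps=\beta(\mu g-L*g)+O(e^{-t/4}),\qquad u'=-U/s-\eps^\circ,\qquad U'=\beta u.
\end{equation}
Without the term $\eps^\circ$, the differential system has the solutions $(u,U)=(\mathrm J_0(x),\frac x2\mathrm J_1(x))$ and $(\mathrm Y_0(x),\frac x2\mathrm Y_1(x))$. Their determinant is $-1/\pi$. Let $\mathbf a(t)$ be the coefficients of $(u,U)$ in this basis. Then
\[
|u|\le Ct^{-1/4}|\mathbf a(t)|,\qquad |U|\le Ct^{1/4}|\mathbf a(t)|,\qquad |\mathbf a'(t)|\le Ct^{1/4}|\eps^\circ|.
\]

\medskip\noindent\emph{Step 3. Weighted bounds.} Let $I(t)=|\mathbf a(t)|+t^{3/4}\sup_\omega|g(t,\omega)|$. We know that $I=O(e^{t/8})$. For large $t_1$ and $t_2$ set
\[
W(t)=e^{(t-t_2)_+/8},\qquad S=\sup_{t\ge t_1}I(t)/W(t)<\infty.
\]
For $t\ge t_1$, \eqref{ode} gives
\begin{equation}\label{epsbd}
|\eps|\le CSt^{-7/4}W(t)+C_1e^{-t/4}.
\end{equation}
Here $C$ is independent of $t_1$ and $t_2$, and $C_1$ is independent of $t_2$. We integrate $\mathbf a'$ from $t_1$ to $t$, use that $W$ is nondecreasing, and then use $g=U/s+\eps$. This yields $S\le Ct_1^{-1/2}S+C_1$. We fix $t_1$ large and let $t_2\to\infty$. It follows that $I$ is bounded, that $\eps=O(t^{-7/4})$, and that $\mathbf a(t)$ has a limit $\mathbf a$.

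If $\mathbf a=0$, we repeat the argument with the nonincreasing weight $W(t)=e^{-\min(t,t_2)/8}$ and integrate $\mathbf a'$ from $t$ to $\infty$. The bound \eqref{epsbd} and the inequality for $S$ are unchanged. Hence $I=O(e^{-t/8})$.

\medskip\noindent\emph{Step 4. The rate.} By Step 3, $(U/s)'=O(t^{-5/4})$. Together with $\eps=O(t^{-7/4})$ this proves \eqref{slow}. Inserting \eqref{slow} in \eqref{ode} gives $\eps=O(t^{-9/4})$. Hence $\mathbf a(t)=\mathbf a+O(t^{-1})$, and \eqref{asym} follows.
\end{proof}

It remains to show that some solution has $\mathbf a\ne0$.

\begin{proposition}\label{pr:zero}
There exist $\theta\in\R$ and $(w,\alpha)\in\ker\TT$, with $\alpha$ and $g^\circ$ real, such that
\begin{equation}\label{tail}
u(t)=t^{-1/4}\big(\sin\vartheta(t)+O(t^{-1})\big),\qquad g(t,\omega)=-\sqrt\beta\,t^{-3/4}\big(\cos\vartheta(t)+O(t^{-1/2})\big),
\end{equation}
where $\vartheta(t)=x-\theta-\frac1{8x}$.
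\end{proposition}

\begin{proof}
Let $(w,\alpha)\in\ker\TT$ have $\mathbf a=0$, and put $\zeta=f\ph+\chi'$. By Lemma~\ref{lm:asym}, $f=O(|q|^{-7/4})$ and $\alpha=\int f$. Therefore $D(q^2)\zeta=w=K_0\zeta$, where the integral converges absolutely. Moreover, $\ip\zeta\cdot$ is a continuous functional on $\YY$, and it determines $(w,\alpha)$.

We claim that this functional annihilates the range of $\TT$. By density it suffices to test it on $\TT(\tilde w,\tilde\alpha)$ with $\tilde w$ compactly supported in $\R^2\setminus\{0\}$. With $\tilde\chi=D(q^2)^{-1}\tilde w$, this vector is $D(q^2)\tilde\chi-K_0\tilde\chi$ plus a multiple of $K_0(\cdot,0)\ph$. The first part is annihilated because $D$ and $K_0$ are symmetric. For the second part, \eqref{KY} gives
\[
\ip\zeta{K_0(\cdot,0)\ph}=\lim_{q\to0}\ip\zeta{K_0(\cdot,q)\ph}=\lim_{q\to0}\ip{w(q)}\ph=0,
\]
because $\ip\ph w=(t+\kappa)g\to0$. This proves the claim.

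Thus the solutions with $\mathbf a=0$ form a space of dimension at most $\dim\operatorname{coker}\TT$, which is $\dim\ker\TT-1$ by Lemma~\ref{lm:Fred}. So there is a solution with $\mathbf a\ne0$.

The conjugation $(w(q),\alpha)\mapsto(\overline{w(-q)},\overline\alpha)$ preserves $\ker\TT$, so we may choose this solution to be invariant under it. Then $\alpha$, $g^\circ$ and $u$ are real, and by \eqref{asym} so is $\mathbf a$. After a normalization, \eqref{tail} follows from $Z_1=-Z_0'$ and the differentiable expansion
\[
\mathrm J_0(x)+i\mathrm Y_0(x)=\sqrt{\frac2{\pi x}}\;e^{i(x-\frac\pi4-\frac1{8x})}\big(1+O(x^{-2})\big).\qedhere
\]
\end{proof}

\section{Approximate eigenvectors}\label{sec:quasi}

We fix the solution from Proposition~\ref{pr:zero}. For $0<z<q_0^2$ we put $T=\log(1/z)$, $\tau=t-T$ and
\[
\chi_z=f_z\ph+\chi',\qquad f_z=\eta f,\qquad \eta=\frac{d(q^2)}{d(q^2+z)}\in(0,1].
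\]
On $\BB$ we shall often use that $t^a\le T^a(1+|\tau|)^{|a|}$ for real $a$, and that
\[
t_z:=\log\frac1{q^2+z}=t-\log(1+e^\tau)\ge\frac{cT}{1+|\tau|}.
\]
The definition of $d$ then gives
\begin{equation}\label{eta}
0\le\eta-\frac1{1+e^\tau}=\frac{\log(1+e^\tau)}{(1+e^\tau)(t_z+\kappa)}\le\frac CT(1+|\tau|)^2e^{-|\tau|}.
\end{equation}
By \eqref{tail} and \eqref{eta}, $\chi_z\in\widetilde\HH$ and
\begin{equation}\label{chinorm}
\|\chi_z\|^2\le Cz^{-1}T^{-3/2}.
\end{equation}
The admissible values of $z$ are those for which $f_z$ has integral $\alpha$.

\begin{lemma}\label{lm:zk}
For every large integer $k$ there is $z_k=e^{-T_k}$ with $\int f_{z_k}=\alpha$ and $\vartheta(T_k)=\pi k+O(k^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{u},
\[
\frac1\pi\Big(\int f_z-\alpha\Big)=-u(T)+\int_{t_0}^\infty(\eta-1_{\tau<0})\,g^\circ(t)\dd t.
\]
The function $(1+e^\tau)^{-1}-1_{\tau<0}$ is odd and decays exponentially. Hence the last integral is $O(T^{-5/4})$, by \eqref{slow} and \eqref{eta}. The left side is real and continuous in $T$, and by \eqref{tail} it equals $-T^{-1/4}(\sin\vartheta(T)+O(T^{-1}))$. The intermediate value theorem proves the lemma, since $T_k$ is of order $k^2$.
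\end{proof}

\begin{proposition}\label{pr:quasi}
For large $k$ we have $\operatorname{dist}(-z_k,\sigma(H))\le Cz_k/k$.
\end{proposition}

\begin{proof}
Let $z=z_k$ and $\Psi=(H_0+z)^{-1}A^*\chi_z$. We shall prove that
\begin{equation}\label{goal}
\|\Gamma(z)\chi_z\|\le Cz^{1/2}T^{-3/4},\qquad \|\Psi\|\ge cz^{-1/2}T^{-1/4}.
\end{equation}
By \eqref{B1} this implies $\|(H+z)\Psi\|\le CzT^{-1/2}\|\Psi\|$, and hence the proposition. We write
\[
\Gamma(z)\chi_z=\big(D(q^2+z)\chi_z-w\big)+\big(w-K_z\chi_z\big).
\]

\medskip\noindent\emph{Step 1. The diagonal part.} By \eqref{fchi}, the first bracket equals
\[
\big(D(q^2+z)-D(q^2)\big)\chi'+(t+\kappa)\,g\,\big(\Theta(q^2+z)-\Theta(q^2)\big).
\]
Since $0\le D(q^2+z)-D(q^2)\le D(z)-D(0)$, the first term has norm $O(zT)$. By \eqref{Dinv} and \eqref{tail}, the second is bounded pointwise by $Ct^{1/4}t_z^{-2}\log(1+e^\tau)$. Its norm is therefore $O(z^{1/2}T^{-7/4})$.

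\medskip\noindent\emph{Step 2. The exchange part.} Let $\delta K=K_0-K_z$. We use $\TT(w,\alpha)=0$, $\int f_z=\alpha$ and \eqref{u}, and obtain
\begin{align*}
w-K_z\chi_z={}&\delta K\chi'+\int\wK_0(\cdot,q')\ph\,1_{\tau>0}f\dd q'+\int\wK_z(\cdot,q')\ph\,(1_{\tau<0}-\eta)f\dd q'\\
&+\int\delta K(\cdot,q')\ph\,1_{\tau<0}f\dd q'+\pi u(T)\,\delta K(\cdot,0)\ph,
\end{align*}
where $f$, $\eta$ and $\tau$ are evaluated at $q'$. The first term is $O(z)$ by Lemma~\ref{lm:K}.

In the second and third terms, $f$ is multiplied by a radial function of modulus at most $\min(1,e^\tau)$. We split $g=g^\circ+(g-g^\circ)$. The first part is $O(t^{-3/4})$, and we apply the second bound of \eqref{K5} to it. The other part is $O(t^{-5/4})$ by \eqref{slow}, and we apply the first bound of \eqref{K5}. Both terms are then at most
\[
C\int_{t_0}^\infty\min(1,e^\tau)\,e^{-t/2}t^{-3/4}\dd t\le Cz^{1/2}T^{-3/4}.
\]

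By \eqref{K1} we have $\|\delta K(q,q')\|\le C\log(1+z/Q)$, and hence $\|\delta K(\cdot,q')\|_2\le Cz(z+q'^2)^{-1/2}$. So the fourth term is at most $Cz^{1/2}\int_{t_0}^Te^{\tau/2}t^{-3/4}\dd t\le Cz^{1/2}T^{-3/4}$. The fifth is $O(z^{1/2}T^{-5/4})$, because $u(T)=O(T^{-5/4})$ by Lemma~\ref{lm:zk}. This proves the first part of \eqref{goal}.

\medskip\noindent\emph{Step 3. The norm of $\Psi$.} By \eqref{B1} and \eqref{split},
\[
\|\Psi\|^2=\int\ip{\chi_z(q)}{D'(q^2+z)\chi_z(q)}\dd q-\ip{\chi_z}{(\partial_zK_z)\chi_z}.
\]
The last term is $O(z^{-1}T^{-3/2})$, by Lemma~\ref{lm:K} and \eqref{chinorm}. Since $D'\ge0$, we may restrict the integral to $z<q^2<2z$. There \eqref{Dexp} gives $\ip\ph{D'\ph}\ge T/2$ and $\|D'\|\le CT$. Also $\eta\ge\frac12$ and $|\cos\vartheta|\to1$ there, so that $|f_z|\ge cz^{-1}T^{-3/4}$. The integral is thus at least $cz^{-1}T^{-1/2}-CT\|\chi'\|^2$. This proves the second part of \eqref{goal}.
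\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Proposition~\ref{pr:count}, the negative spectrum of $H$ is discrete. Let $x_k$ be the value of $x$ at $t=T_k$. By Lemma~\ref{lm:zk}, $x_k-\frac1{8x_k}=\pi k+\theta+O(k^{-2})$. Together with \eqref{x} this gives
\[
\frac{27}2\,(T_k+\kappa+\beta\mu)=x_k^2=(\pi k+\theta)^2+\frac14+O(k^{-1}).
\]
Since $C_*=e^{\beta\mu-1/54}$, it follows that
\[
z_k=C_*e^\kappa\exp\Big(-\frac2{27}(\pi k+\theta)^2\Big)\big(1+O(k^{-1})\big).
\]
By Proposition~\ref{pr:quasi}, for each $k\ge k_0$ there is an eigenvalue $e_k=-z_k(1+O(k^{-1}))$. These eigenvalues are distinct if $k_0$ is large.

On the other hand, Proposition~\ref{pr:count} gives $N(z_k/2)\le k+C$. So apart from $e_{k_0},\dots,e_k$, the number of eigenvalues below $-z_k/2$ is bounded uniformly in $k$, multiplicities included. Letting $k\to\infty$, we see that the sequence $(e_k)$ exhausts the negative eigenvalues up to finitely many. Hence $E_n=e_{n+j}$ for a fixed integer $j$ and all large $n$, and these eigenvalues are simple. Replacing $\theta$ by $\theta+\pi j$ gives \eqref{law}.
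\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Now $r\in\R^2$ describes the first three particles, $\rho,R,q\in\R$, and $A\Psi=\sqrt5\,v\widehat\Psi$. The computation in Section~\ref{sec:aux} gives \eqref{split} and \eqref{K}, with
\[
p=\frac{q+4q'}{\sqrt{15}},\qquad p'=\frac{q'+4q}{\sqrt{15}},\qquad Q=\frac{16}{15}\Big(q^2+q'^2+\frac12qq'\Big),
\]
and with the prefactor $\beta_1=8/(\pi\sqrt{15})$ in \eqref{K}. We put $v_0=v/\sqrt{4\pi}$ and normalize $\ph$ by $\ip{v_0}\ph=1$. In place of \eqref{Dexp} we have $D(\lambda)=D(0)+\sqrt\lambda\pr{v_0}+O(\lambda)$.

The proofs of $\ker D(0)=\C\ph$, of \eqref{coer} and of \eqref{K1}--\eqref{K4} are unchanged, except that $\beta_1$ replaces $\beta/\pi$ in \eqref{K3}. The operators $K_z$ are again compact. They converge in norm to $K_0$, because $\log(1+z/Q)\to0$ in $L^2(\R^2)$.

\medskip\noindent\emph{Step 1. Reduction to a scalar form.} Let $z\le q_0^2$. For $f\in L^2(-q_0,q_0)$ with $\int f=0$ we set
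\[
\|f\|_z^2=\int\sqrt{q^2+z}\,|f|^2\dd q,\qquad \mathcal L[f]=\beta_1\iint\log\frac1{Q+z}\,\overline{f(q)}f(q')\dd q\dd q'.
\]
Let $n(a,z)$ be the number of negative eigenvalues of the form $a\|f\|_z^2-\mathcal L[f]$ on these functions. We claim that for every $\epsilon\in(0,1)$ there is $q_0$ such that, for small $z$,
\begin{equation}\label{sandwich}
n(1+\epsilon,z)\le N(z)\le n(1-\epsilon,z)+C_\epsilon.
\end{equation}

By \eqref{K2}, $\|\wK_z(\cdot,q')\|_2\le C|q'|^{1/2}$. So $|q|^{1/2}f\mapsto K_z(f\ph)$ has Hilbert--Schmidt norm at most $C\sqrt{q_0}$. By \eqref{K4}, $\ip{f\ph}{K_z(f\ph)}$ differs from $\mathcal L[f]$ by at most $Cq_0^{3/4}\|f\|_z^2$. For small $\lambda$, \eqref{Dlow} holds with $(1-\epsilon/3)\sqrt\lambda$ in place of $\lambda(t-C)$. In Step 2 of Proposition~\ref{pr:count}, a bounded number of conditions makes the mixed term smaller than $\frac12c_0\|\chi'\|^2+\frac\epsilon3\|f\|_z^2$. Steps 1 and 2 of that proof therefore give the upper bound in \eqref{sandwich}.

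For the lower bound let $\Psi=(H_0+z)^{-1}A^*(f\ph)$. The estimates above give $\|\Gamma(z)f\ph\|^2\le Cq_0\|f\|_z^2$. By \eqref{B2},
\[
\ip\Psi{(H+z)\Psi}\le\big(1+Cq_0^{3/4}\big)\|f\|_z^2-\mathcal L[f],
\]
which proves \eqref{sandwich}.

\medskip\noindent\emph{Step 2. Counting.} Following Minlos and Faddeev \cite{MF}, we substitute $q=\sqrt z\sinh\tau$ and $g=f\,\mathrm dq/\mathrm d\tau$. Then $\|f\|_z=\|g\|$, and $|\tau|<T_1=\frac12\log(1/z)+O(1)$. Moreover,
\[
Q+z=\tfrac{16}{15}\,z\,\big(\cosh(\tau-\tau')+\tfrac14\big)\big(\cosh(\tau+\tau')-\tfrac14\big).
\]
On functions with integral zero, convolution with $-\log(\cosh\tau+\cos b)$, $0<b<\pi$, has the symbol $2\pi\cosh(bs)/(s\sinh\pi s)$. We use this for $b=\frac\pi2\mp\arcsin\frac14$. The form $\mathcal L$ splits into an even and an odd part. On odd functions its symbol is negative. On even functions the symbol is
\[
m(s)=\frac{16}{\sqrt{15}}\,\frac{\cosh(s\arcsin\frac14)}{s\sinh(\pi s/2)},
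\]
which decreases strictly from $\infty$ to $0$ on $s>0$.

The kernel of the even part is $-2\beta_1|\tau-\tau'|$ plus an exponentially decaying function of $\tau-\tau'$. Replacing this function by its $2T_1$-periodization is a perturbation with bounded Hilbert--Schmidt norm. The new form is diagonal in the basis $\cos(\pi k\tau/T_1)$, $k\ge1$, with eigenvalues $m(\pi k/T_1)$. Hence $n(a,z)/T_1\to m^{-1}(a)/\pi$ for every $a>0$. Since $m(s_0)=1$, the theorem follows from \eqref{sandwich} as $\epsilon\to0$.
\end{proof}

\appendix

\section{Green's functions and a Schur test}\label{appA}

In terms of modified Bessel functions, the Green's functions of $-\Delta+\lambda$ in two and four dimensions are
\[
G^2_\lambda(r)=\frac{\mathrm K_0(\sqrt\lambda|r|)}{2\pi},\qquad G^4_\lambda(\xi)=\frac{\sqrt\lambda\,\mathrm K_1(\sqrt\lambda|\xi|)}{4\pi^2|\xi|}.
\]
The series for $\mathrm K_0$ and $\mathrm K_1$ give, as $\lambda\to0$ and uniformly on bounded sets,
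\begin{align}
G^2_\lambda(r)&=\frac1{4\pi}\Big(\log\frac4{\lambda r^2}-2\gamma\Big)+O(\lambda|\log\lambda|),\label{G2}\\
G^4_\lambda(\xi)&=\frac1{4\pi^2\xi^2}-\frac\lambda{16\pi^2}\Big(\log\frac4{\lambda\xi^2}+1-2\gamma\Big)+O(\lambda^2|\log\lambda|).\label{G4}
\end{align}
The remainders obey the same bounds after application of $\lambda\partial_\lambda$.

\begin{lemma}\label{lm:G}
For $\lambda>0$ we have $\GG(\lambda)=\frac1{4\pi}\ell(\lambda)\pr v+\GG_1(\lambda)$, where
\[
\|\GG_1(\lambda)\|\le\frac C{1+\lambda},\qquad \|\GG_1'(\lambda)\|\le\frac{C\ell(\lambda)}{1+\lambda}.
\]
\end{lemma}

\begin{proof}
For small $\lambda$ this follows from \eqref{G2}. For the other values, note that $\GG(\lambda)=S^*(-\Delta_r+\lambda)^{-1}S$ with the bounded operator $S\chi=\int v\chi\dd\rho$. Hence $\|\GG(\lambda)\|\le C/\lambda$ and $\|\GG'(\lambda)\|\le C/\lambda^2$.
\end{proof}

The Schur test with the weight $|q|^{-1}$ shows that, for $F,G\in L^2(\R^2)$,
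\begin{equation}\label{Schur}
\iint\frac{|F(q)||G(q')|}{q^2+q'^2}\dd q\dd q'\le\pi^2\|F\|\,\|G\|.
\end{equation}

\section{Identities related to the Krein formula}\label{appB}

Let $H_0\ge0$ be self-adjoint, let $A$ be bounded, and let $J=P_+-P_-$ be a self-adjoint involution. Define $H=H_0-A^*JA$, and define $\Gamma(z)$ by \eqref{Gamma}.

\begin{lemma}
Let $z>0$. If $\Psi=(H_0+z)^{-1}A^*\chi$, then
\begin{gather}
(H+z)\Psi=A^*J\Gamma(z)\chi,\qquad \|\Psi\|^2=\ip\chi{\Gamma'(z)\chi},\label{B1}\\
\ip\Psi{(H+z)\Psi}=\ip\chi{\Gamma(z)\chi}-\ip{\Gamma(z)\chi}{J\Gamma(z)\chi}.\label{B2}
\end{gather}
If $\Psi$ is any vector in the form domain and $P_+\chi=P_+A\Psi$, then
\begin{equation}\label{B3}
\ip\Psi{(H+z)\Psi}\ge\ip\chi{\Gamma(z)\chi}.
\end{equation}
\end{lemma}

\begin{proof}
The identities \eqref{B1} follow from the definitions. For arbitrary $\Psi$ and $\chi$, put $\Phi=\Psi-(H_0+z)^{-1}A^*\chi$ and $\zeta=A\Psi-J\chi$. Expanding both squares shows that
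\[
\ip\Psi{(H+z)\Psi}=\ip\chi{\Gamma(z)\chi}+\ip\Phi{(H_0+z)\Phi}-\ip\zeta{J\zeta}.
\]
If $\Phi=0$, then $\zeta=-\Gamma(z)\chi$, and we obtain \eqref{B2}. If $P_+\zeta=0$, then the last two terms are nonnegative, and we obtain \eqref{B3}.
\end{proof}

\end{document}
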